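\documentclass[12pt]{amsart}
\usepackage{a4,amssymb,amsthm,amsmath,enumerate}

\newcommand{\br}[1]{{\mathsf{Br}}(#1)}
\newcommand{\ind}{\mathsf{ind}}
\newcommand{\per}{\mathsf{per}}
\newcommand{\SB}{\mathsf{SB}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\Res}{\mathsf{Res}}
\newcommand{\pt}{\mathsf{pt}}
\newcommand{\I}{\mathsf{I}}
\newcommand{\oA}{\overline{A}}
\newcommand{\oR}{\overline{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\ls}[1]{(\!(#1)\!)}
\renewcommand{\deg}{\mathsf{deg}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}

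\title[Prescribed Brauer index and symbol length]{Fields with prescribed Brauer $2$-torsion index and symbol length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all integers $2\leq n\leq k\leq 2^{n-1}$, a field of cohomological dimension at most $3$ is constructed whose Brauer $2$-torsion index is $n$ and whose $2$-symbol length is $k$. The method also gives, for each $n\geq 2$, a field of Brauer dimension at most $n$ which has $u$-invariant $2^{n+1}$ but no anisotropic $4$-fold Pfister form, and whose rational function field has Brauer dimension at least $2n+1$. For $n\geq 3$, the symbol lengths of this field at the different primes are unbounded. The proofs use a deformation of the second Morava $K$-theory.

\medskip\noindent
{\sc Keywords:} central simple algebra, index, symbol length, Brauer dimension, $u$-invariant, generalised Severi--Brauer variety, algebraic cobordism

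\medskip\noindent
{\sc Classification (MSC 2020):} 11E04, 11E81, 14C25, 16K50
\end{abstract}

\maketitle

\section{Introduction}

All fields in this article have characteristic $0$.
Given a field $F$, we write $\ind(\alpha)$ and $\per(\alpha)$ for the index and the period of a class $\alpha$ in the Brauer group $\br{F}$.
If $p$ is a prime and $p\alpha=0$, let $\lambda^2_p(\alpha)$ be the least number of algebras of degree $p$ whose classes add up to $\alpha$. Set
\begin{eqnarray*}
\lambda^2_p(F)&=&\sup\{\lambda^2_p(\alpha)\mid \alpha\in\br{F},\ p\alpha=0\}\,,\\
\lambda'(F)&=&\sup\{\log_2\ind(\alpha)\mid \alpha\in\br{F},\ 2\alpha=0\}\,.
\end{eqnarray*}
As in \cite{Bec23}, we call $\lambda'(F)$ the \emph{Brauer $2$-torsion index} and $\lambda^2(F)=\lambda^2_2(F)$ the \emph{$2$-symbol length} of $F$.
The \emph{Brauer dimension} of $F$ is the least $n$ such that $\ind(\alpha)$ divides $\per(\alpha)^n$ for all Brauer classes $\alpha$ over all finite extensions of $F$.
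Finally, $u(F)$ is the supremum of the dimensions of anisotropic quadratic forms over $F$, and $\I^mF$ is the $m$th power of the fundamental ideal of the Witt ring.

One would like to know how far a bound on the indices of Brauer classes controls the other invariants of a field; see \cite{Kah00}, \cite{ABGV11} and \cite{Kra16}.
Refining a theorem of B.~Kahn on $\lambda^2(F)$, K.J.~Becher \cite{Bec23} proved that $\I^{2\lambda'(F)+2}F=0$ for nonreal $F$ with $\lambda'(F)<\infty$, and he drew attention to the problem of comparing $\lambda^2(F)$ with $\lambda'(F)$.
One always has $\lambda'(F)\leq\lambda^2(F)$. Equality holds if $\lambda'(F)\leq 2$, by A.A.~Albert's theorem \cite{Alb32}, and if $F$ has cohomological dimension at most $2$, by \cite{Kah90}.
If $\lambda'(F)=3$, then $\lambda^2(F)\leq 4$, by a theorem of J.-P.~Tignol \cite{Tig78}.

For a single algebra, the symbol length can exceed the logarithm of the index \cite{ART79}, \cite{Jac91}, \cite{Kar98}, even over a field of cohomological dimension $3$ \cite{Bar14}.
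This does not separate the two field invariants, because the same field may carry other algebras of much larger index.
To our knowledge, no field with $\lambda'(F)\neq\lambda^2(F)$ has been exhibited.
We show that the indices of \emph{all} algebras can be lowered to a given bound while a prescribed symbol length is retained.

\begin{thm*}[Theorem \ref{T1}]\label{T:pairs}
Let $n,k$ be integers with $2\leq n\leq k\leq 2^{n-1}$. There exists a field $F$ of cohomological dimension at most $3$ such that
$$\lambda'(F)=n\quad\mbox{ and }\quad\lambda^2(F)=k\,.$$
\end{thm*}

By the results of Albert and Tignol, this lists all possible pairs with $n=2$ or $n=3$. By Kahn's result, the cohomological dimension cannot be lowered when $k>n$.
The theorem also shows that Becher's bound on the nilpotence index of $\I F$ can be exponentially smaller than the bound in terms of $\lambda^2(F)$.

The second main result treats all primes and all finite extensions at once.

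\begin{thm*}[Theorem \ref{T2}]\label{T:all}
For every $n\geq 2$ there exists a field $F\supseteq\cc$ with the following properties.
\begin{enumerate}[$(a)$]
\item The Brauer dimension of $F$ is at most $n$.
\item $\lambda^2_p(F)>1+p+\dots+p^{n-2}$ for every prime $p$.
\item $\I^4F=0$ and $u(F)=2^{n+1}$.
\item For every prime $p$, the rational function field $F(s)$ has a Brauer class of period $p$ and index $p^{2n+1}$.
\end{enumerate}
\end{thm*}

\begin{cor*}
A field of finite Brauer dimension which contains all roots of unity need not admit a bound on $\lambda^2_p$ independent of $p$. Moreover, there is no constant $c$ such that adjoining one variable always raises the Brauer dimension by at most $c$.
\end{cor*}
\begin{proof}
For $n=3$, part $(b)$ gives $\lambda^2_p(F)\geq p+2$. By $(a)$ and $(d)$, the Brauer dimensions of $F(s)$ and $F$ differ by at least $n+1$.
\end{proof}

A jump of the Brauer dimension from $0$ to at least $2$ follows from the examples of J.-L.~Colliot-Th\'el\`ene and D.~Madore \cite{CTM04}.
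Iterated power series fields over $\cc$ have a $u$-invariant which is exponential in $\lambda'$, but there this is caused by large anisotropic Pfister forms. In $(c)$, all anisotropic Pfister forms have dimension at most $8$.

We do not decide whether $\lambda'(F)<\infty$ implies $u(F)<\infty$ for nonreal $F$, nor whether finiteness of the Brauer dimension passes from $F$ to $F(s)$. Parts $(c)$ and $(d)$ only limit the bounds that a positive answer could give. We also prove no upper bound on $\lambda^2(F)$ for $\lambda'(F)>3$.

The fields are towers of function fields, as in A.S.~Merkurjev's construction of fields with even $u$-invariant \cite{Mer91}. Controlling such a tower through the rationality of cycles is the approach of A.~Vishik \cite{Vis09}; see \cite{Kar26} for recent progress.
The closest precedent for our method is the theorem of A.~Lavrenov and P.~Sechin \cite{LS25}, based on work of Sechin and E.~Shinder, that function fields of large quadrics create no new rational classes in Morava $K$-theory.
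We prove a statement of this kind for generalised Severi--Brauer varieties (Proposition \ref{P:SB}). It holds in a deformation of Morava $K$-theory, up to an order which is proportional to the bound imposed on the index.

\section{A formal group law and rational classes}\label{S:FGL}

Fix a prime $p$. Let $\Phi$ be the $p$-typical formal group law over $\zz_p\ps{v}$ with Hazewinkel parameters $v_1=v$, $v_2=1$ and $v_i=0$ for $i>2$; see \cite[Appendix A2]{Rav86}. Its logarithm is $\sum_{i\geq 0} \ell_it^{p^i}$, where $\ell_{-1}=0$, $\ell_0=1$ and $p\ell_i=v^{p^{i-1}}\ell_{i-1}+\ell_{i-2}$.
By Mishchenko's formula, the differential of the logarithm is
$$\omega=\sum_{j\geq 0}[\pp^j]\,t^j\,dt\,,$$
where $[\pp^j]$ is the image of the class of projective space in the Lazard ring $\mathbb L$ under the homomorphism classifying $\Phi$.

Set $R=\ff_p\ps{v}$. The recursion for $\ell_i$ shows that in $R$ we have
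\begin{equation}\label{E:P}
[\pp^{p-1}]=v\quad\mbox{ and }\quad [\pp^j]\in vR\ \mbox{ for all } j>0\,.
\end{equation}
Over $R$, multiplication by $p$ is given by $[p](t)=\Phi(vt^p,t^{p^2})$. This is a power series in $t^p$, and
\begin{equation}\label{E:U}
[p](t)=t^p\,U\,,\qquad U=t^{p^2-p}+v\,\varepsilon\,,\qquad \varepsilon\in 1+tR\ps{t}\,.
\end{equation}
Hence $R\ps{t}/(U)=\ff_p\ps{t}$, and in this ring $v$ is a unit multiple of $t^{p^2-p}$.

Over an Artinian local ring, a power series with at least one invertible coefficient is invertible as a Laurent series. In particular it is not a zero divisor. For $n\geq 2$ we set
$$e_n=1+p+\dots+p^{n-2}\,.$$

\begin{lem}\label{L:FGL}
Let $n\geq 2$, $d=p^n$ and $\oR=R/v^{e_n}R$. Over $\oR$ the following hold.
\begin{enumerate}[$(a)$]
\item $[p](t)$ divides $t^d$ in $\oR\ps{t}$, but it does not divide $t^{d-1}$.
\item $t^d=G([p](t))$ for some $G\in\oR\ps{T}$.
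\item $\Res\big([p](t)^j\,t^{-d}\,\omega\big)=0$ for all $j\geq 0$.
\end{enumerate}
\end{lem}
\begin{proof}
$(a)$ Since $e_n(p^2-p)=d-p$, we have $\oR\ps{t}/(U)=\ff_p[t]/(t^{d-p})$. Now use \eqref{E:U}.

$(b)$ Let $H=\oR\ps{y}/([p](y))$, an Artinian local ring. Call $f\in\oR\ps{t}$ invariant if $f(\Phi(t,y))=f(t)$ in $H\ps{t}$. The series $[p](t)$ is invariant. So is $t^d$, because $H$ has characteristic $p$ and $y^d=0$.
If $f$ is invariant, then setting $t=0$ gives $f=f(0)+[p](t)f_1$ with $f_1\in\oR\ps{t}$. As $[p](t)$ is not a zero divisor in $H\ps{t}$, the series $f_1$ is again invariant. Iterating this, we write $f$ as a power series in $[p](t)$.

$(c)$ We first compute in the $(p,v)$-adic completion of $\zz_p\ps{v}\ls{t}$. There $\phi=[p](t)$ equals $t^{p^2}(1+z)$ with $z\equiv 0$ modulo $(p,v)$, so $\phi$ is invertible.
Exact differentials have no residue, and $\zz_p\ps{v}$ is torsion-free. Hence $\Res(\phi^i\,d\phi)=0$ for $i\neq -1$ and $\Res(z^i\,dz)=0$ for $i\geq 0$, and the latter gives $\Res(d\phi/\phi)=p^2$.
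Since $\phi^*\omega=p\,\omega$, we obtain for all $j\in\zz$ that
$$p\,\Res(\phi^j\omega)=\Res(\phi^*(t^j\omega))=p^2\,\Res(t^j\omega)\,.$$
So $\Res(\phi^j\omega)$ is divisible by $p$ and vanishes in $\oR$.
The series $G$ in $(b)$ is invertible in $\oR\ls{T}$. Thus $t^{-d}$ is a Laurent series in $[p](t)$ over $\oR$, and the claim follows.
\end{proof}

For a smooth quasi-projective variety $X$ over a field $F$, let
$$A(X)=\Omega^*(X)\otimes_{\mathbb L}R\,,$$
where $\Omega^*$ is algebraic cobordism. We ignore the grading.
We use the following facts from \cite{LM07}.
The theory $A$ has pull-backs, projective push-forwards and Chern classes, all compatible with field extensions. It takes the value $R$ on the spectrum of a field. It satisfies the projection formula, the Whitney formula, the projective bundle theorem and homotopy invariance for affine bundles, and $c_1(\mathcal L\otimes \mathcal L')=\Phi(c_1(\mathcal L),c_1(\mathcal L'))$.
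Restriction to an open subset is surjective, and its kernel consists of the classes coming from the complement.
The theory commutes with filtered unions of base fields, and restriction to the generic fibre of a smooth morphism is surjective.

Let now $X$ be a projective homogeneous $F$-variety. We set $\oA(X)=A(X_{\overline F})$, where $\overline F$ is an algebraic closure of $F$.
As $X_{\overline F}$ is cellular, homogeneous lifts to $\Omega^*$ of a basis of its Chow group give an $R$-basis of $\oA(X)$; see \cite{NZ06}. In particular, $\oA(X)$ does not change under extension of $F$.
We write
$$M(X)\subseteq\oA(X)$$
for the image of $A(X)$, and call the elements of this $R$-subalgebra \emph{rational}.
All $\overline F$-points of $X$ have the same class $\pt\in\oA(X)$. Push-forward to the base is denoted by $\deg:\oA(X)\to R$.

\begin{lem}\label{L:corr}
Let $X$ and $Y$ be projective homogeneous $F$-varieties and $y\in M(Y_{F(X)})$. There exist an $R$-linear map $\varphi:\oA(X)\to\oA(Y)$ and a class $x\in M(X)$ such that
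$$\varphi(\pt)=y\,,\qquad \varphi(M(X))\subseteq M(Y)\,,$$
and $\deg(\varphi(\xi))=\deg(x\xi)$ for all $\xi\in\oA(X)$.
\end{lem}
\begin{proof}
Lift $y$ to a class $c\in A(X\times Y)$. Set $\varphi(\xi)=\mathsf{pr}_{Y*}(c\cdot \mathsf{pr}_X^*\xi)$ and $x=\mathsf{pr}_{X*}(c)$.
Then $\varphi(\pt)$ is the restriction of $c$ to the fibre over any geometric point of $X$. Taking a geometric generic point, we get $\varphi(\pt)=y$. The inclusion is clear, and the last identity is the projection formula.
\end{proof}

For $e\geq 1$, we call $X$ \emph{$e$-admissible at $p$} if
$$\pt\in M(X)+v^e\oA(X)\quad\mbox{ and }\quad v^m\pt\in M(X)\ \mbox{ for some } m\geq 0\,.$$
In this case, Lemma \ref{L:corr} yields for every projective homogeneous $Y$ that
\begin{equation}\label{E:adm}
M(Y_{F(X)})\subseteq M(Y)+v^e\oA(Y)\quad\mbox{ and }\quad v^mM(Y_{F(X)})\subseteq M(Y)\,.
\end{equation}
If $X$ has a zero-cycle of degree prime to $p$, then $\pt\in M(X)$, so $X$ is $e$-admissible at $p$ for all $e$.

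\section{Computing point classes via Chern classes}

Let $n\geq 2$ and $d=p^n$. Consider a finite field extension $L/F$ and a central simple $L$-algebra $B$ with $p[B]=0$ whose degree $N$ is a power of $p$ greater than $d$. Let $\SB_d(B)$ be the variety of right ideals of $B$ of reduced dimension $d$. We call the Weil restriction
$$X=\mathsf R_{L/F}(\SB_d(B))$$
a \emph{$p^n$-index variety} over $F$. It has an $F$-point if and only if $\ind(B)$ divides $p^n$. Restricting a closed point of $\SB_d(B)$ of $p$-power degree, we see that $X$ has a zero-cycle of $p$-power degree.

\begin{prop}\label{P:SB}
Every $p^n$-index variety is $e_n$-admissible at $p$.
\end{prop}
\begin{proof}
Over $\overline F$, the variety $X$ is a product of $[L:F]$ Grassmannians of $d$-planes in $N$-space. Let $\mathcal S$ be the direct sum of the duals of their tautological bundles, and let $z_1,z_2,\dots$ be the Chern roots of $\mathcal S$. A general section of $\mathcal S^{\oplus(N-d)}$ vanishes at a single reduced point. Hence
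$$\pt=\prod_i z_i^{N-d}\,.$$

We claim that the class $\psi^p(\mathcal S)$ given by the $p$th Adams operation comes from $K_0(X)$.
As $p[B]=0$, the variety $\SB_d(B)$ is the twist of a Grassmannian by a torsor under $\GL_N/\mu_p$.
By Newton's formula, $\psi^p$ of the dual tautological bundle is an integral combination of tensor products of its exterior powers, each product being of total degree $p$. These bundles are equivariant under $\GL_N/\mu_p$, so they descend to $\SB_d(B)$. Pulling them back along $X_L\to\SB_d(B)$ and pushing them forward along $X_L\to X$ proves the claim.

The Chern classes of $\psi^p(\mathcal S)$ are the elementary symmetric functions in the $[p](z_i)$. It follows that $\prod_i f([p](z_i))\in M(X)$ for every $f\in R\ps{T}$.
Taking for $f$ a lift of $G^{(N-d)/d}$, with $G$ as in Lemma \ref{L:FGL}, we get a rational class congruent to $\pt$ modulo $v^{e_n}$.
Taking $f=T^{(N-d)/p}$, we get the rational class $\pt\cdot\prod_iU(z_i)^{(N-d)/p}$. Since $U(0)=v$, this class equals $v^m\pt$ for some $m$.
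\end{proof}

For the rest of this section let $p=2$. Let $X$ be the projective quadric of a nondegenerate quadratic form $q$ over $F$ of dimension $2r$ or $2r+1$, where $r\geq 2$. Let $h\in M(X)$ be the hyperplane class and $l\in\oA(X)$ the class of $\pp(W)$, where $W$ is a totally isotropic subspace of dimension $r$ over $\overline F$.
The classes $h^i$ and $h^il$ with $0\leq i<r$ form a basis of $\oA(X)$, and $\pt=h^{r-1}l$.

\begin{lem}\label{L:quadric}
Set $g=t^2U$ if $\dim q=2r$, and $g=tU$ if $\dim q=2r+1$. The rule $f\mapsto f(h)\,l$ defines an isomorphism
$$R\ps{t}/(t^r,g)\longrightarrow \oA(X)/R[h]\,,$$
which sends $t^{r-1}$ to $\pt$.
\end{lem}
\begin{proof}
In view of the basis, it suffices to show that $h^r=g(h)\,l$.
The $r$ linear forms defining $W^\perp$ have no common zero on $X_{\overline F}$ outside $\pp(W)$. So $h^r$ vanishes on the complement of $\pp(W)$, and therefore $h^r=f(h)\,l$ for some $f\in R[t]$. Pushing forward to the ambient projective space gives
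$$[2](t)\,t^r\equiv f\,t^{\dim q-r}\pmod{t^{\dim q}}\,.$$
By \eqref{E:U}, this means that $f\equiv g$ modulo $t^r$.
\end{proof}

\begin{prop}\label{P:quadric}
Let $n\geq 2$.
\begin{enumerate}[$(a)$]
\item If $\dim q$ is odd, then $v\cdot\pt\in M(X)$. If $\dim q=2^{n+1}+1$, then $X$ is $e_n$-admissible at $2$.
\item If $q$ is a $4$-fold Pfister form, then $\pt\in M(X)$.
\item If $q$ is the generic form of dimension $2^{n+1}$ over a field $K$, so that $F$ is the rational function field over $K$ in the coefficients of $q$, then $\pt\notin M(X)+v^{e_n}\oA(X)$.
\item If $\dim q$ is odd and the even Clifford algebra $C_0(q)$ is not split, then $\pt\in M(X)$ or $M(X)=R[h]$.
\end{enumerate}
\end{prop}
\begin{proof}
We identify $Q=\oA(X)/R[h]$ with $R\ps{t}/(t^r,g)$.

$(a)$ For odd $\dim q$ we have
\begin{equation}\label{E:Q}
Q/tQ=R\quad\mbox{ and }\quad tQ\simeq R\ps{t}/(t^{r-1},U)=\ff_2[t]/(t^{r-1})\,.
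\end{equation}
The class $\pt$ generates the smallest nonzero submodule of $tQ$, which is annihilated by $v$. If $r=2^n$, then $g$ divides $t^{r-1}$ modulo $v^{e_n}$, by Lemma \ref{L:FGL}~$(a)$. Hence $\pt\in R[h]+v^{e_n}\oA(X)$.

$(b)$ Here $r=8$ and $g\equiv t^4$ modulo $v$, so $\pt\in M(X)+v\oA(X)$. As $q$ is hyperbolic over $F(X)$, we have $M(X_{F(X)})=\oA(X)$. Lemma \ref{L:corr} now gives $\oA(X)=M(X)+v\oA(X)$. By Nakayama's Lemma, $M(X)=\oA(X)$.

$(c)$ The total space of the universal quadric is a vector bundle over projective space, and $X$ is its generic fibre over the space of forms. Hence $M(X)=R[h]$. By Lemma \ref{L:FGL}~$(a)$, the class of $t^{r-1}$ in $Q/v^{e_n}Q$ is nonzero.

$(d)$ By \eqref{E:Q}, it suffices to show that the $R[t]$-submodule $M(X)/R[h]$ of $Q$ lies in $tQ$. For this we may enlarge $F$.
Function fields of forms of dimension at least $5$ split no nontrivial Brauer class. So we may assume that $q$ has a totally isotropic subspace $W_0$ of dimension $r-1$ and an anisotropic part of dimension $3$.
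The totally isotropic subspaces of dimension $r$ containing $W_0$ are then parametrised by a conic $C$ without $F$-points. Let $P\to C$ be the tautological $\pp^{r-1}$-bundle. Pull-back along $P\to X$, followed by push-forward to $C$, gives an $R$-linear map
$$\theta:\oA(X)\longr\!\!\!\!\!\!\!\!\!\!\!\!\phantom{\longrightarrow}\oA(C)/M(C)\,,$$
which vanishes on $M(X)$.
The module $A(C)$ is generated by $1$ and the classes of closed points. These points have even degree and $2=0$ in $R$, so $M(C)=R\cdot 1$. Thus the target of $\theta$ is free on the class of a point.

The variety $P$ maps birationally onto $X\cap\pp(W_0^\perp)$, whose intersection number with $l$ is $1$. So $\theta(l)$ is the class of a point. Hence $\theta$ induces a surjection $Q\to R$. By \eqref{E:Q}, the kernel of such a surjection is the torsion submodule $tQ$.
\end{proof}

\section{Measuring symbol length via degrees}

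Let $p$ again be any prime. Let $D$ be a central simple $F$-algebra with $p[D]=0$ whose degree $N>1$ is a power of $p$, and let $Y$ be its Severi--Brauer variety. Then $\oA(Y)=R[h]/(h^N)$ with $h=c_1(\mathcal O(1))$, and $\deg(h^i)=[\pp^{N-1-i}]$.
For $k\geq 1$, we say that $D$ satisfies \emph{Condition $(S_k)$} over $F$ if
$$M(Y)\subseteq R[h^p]\quad\mbox{ and }\quad \deg(M(Y))\subseteq v^kR\,.$$

\begin{prop}\label{P:length}
If $D$ satisfies $(S_k)$, then $\lambda^2_p([D])\geq k$.
\end{prop}
\begin{proof}
Assume that $[D]=[B_1]+\dots+[B_j]$ with algebras $B_i$ of degree $p$. Let $Z$ be the product of their Severi--Brauer varieties. The line bundle $\mathcal O(1,-1,\dots,-1)$ on $(Y\times Z)_{\overline F}$ has trivial obstruction in $\br{F}$, so it descends to $Y\times Z$. Let $c$ be the $(N-1)$st power of its first Chern class.

The class $w=\mathsf{pr}_{Z*}(c)\in M(Z)$ restricts to $1$ at a geometric point of $Z$. So $w-1$ is nilpotent and $w$ is invertible in $M(Z)$. The class $\mathsf{pr}_{Y*}(c\cdot\mathsf{pr}_Z^*w^{-1})$ lies in $M(Y)$, and by \eqref{E:P} its degree is
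$$\deg(ww^{-1})=[\pp^{p-1}]^j=v^j\,.$$
Therefore $j\geq k$.
\end{proof}

Let $\Gamma=\GL_N/\mu_p$ over a field $K$, and choose an embedding $\Gamma\subseteq\GL_m$. The generic fibre $E$ of $\GL_m\to\GL_m/\Gamma$ is a $\Gamma$-torsor over $F=K(\GL_m/\Gamma)$. It defines an $F$-algebra $D$ of degree $N$ with $p[D]=0$. We call $D$ a \emph{generic algebra} of degree $N$ and period $p$ over $K$.

\begin{prop}\label{P:generic}
Let $n\geq 2$. A generic algebra of degree $p^{n+1}$ and period $p$ satisfies $(S_k)$ for all $k\leq e_n+1$.
\end{prop}
\begin{proof}
As $\GL_m$ is open in an affine space, the $R$-module $A(E)$ is generated by $1$.
We have $Y=E/\Pi$, where $\Pi\subseteq\Gamma$ is the stabiliser of a line $\ell\subseteq K^N$.
The action of $\Pi$ on $\ell^{\otimes -p}$ and on $\mathsf{Hom}(\ell,K^N/\ell)$ identifies the quotient of $\Pi$ by its unipotent radical with $\GL_1\times\GL_{N-1}$.
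Hence $E$ is an affine bundle over the variety of pairs consisting of a frame of $\mathcal O(p)$ and a frame of the tangent bundle $T_Y$.

The frame bundle of a vector bundle $\mathcal V$ on $Y$ is obtained from its complete flag bundle by removing the zero sections from the tautological line bundles and then passing to iterated affine bundles. By localisation and the projective bundle theorem, the value of $A$ on it is $A(Y)/(c_i(\mathcal V)\mid i>0)$.
So $A(E)$ is the quotient of $A(Y)$ by the ideal generated by $c_1(\mathcal O(p))$ and the $c_i(T_Y)$ with $i>0$. These classes are nilpotent, and it follows that they generate $A(Y)$ as an $R$-algebra.

In $\oA(Y)$, the total Chern class of $T_Y$ is $(1+h)^N=1$. Thus $M(Y)$ is spanned by the powers of $[p](h)$, and hence it lies in $R[h^p]$. By Lemma \ref{L:FGL}~$(c)$,
$$\deg([p](h)^j)=\Res\big([p](t)^j\,t^{-N}\,\omega\big)\in v^{e_{n+1}}R\,.$$
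Since $e_{n+1}\geq e_n+1$, this finishes the proof.
\end{proof}

\begin{prop}\label{P:stable}
Assume that $D$ satisfies $(S_k)$ over $F$. Then it satisfies $(S_k)$ over $F'$ in each of the following cases.
\begin{enumerate}[$(a)$]
\item $F'/F$ is finite of degree prime to $p$.
\item $F'=F(X)$, where $X$ is $e$-admissible at $p$ and $k\leq e+1$.
\item $p=2$ and $F'=F(X)$, where $X$ is the quadric of a form $q$ of dimension $2k+3$ such that $C_0(q)$ is not split.
\end{enumerate}
\end{prop}
\begin{proof}
Let $y\in M(Y_{F'})$.

$(a)$ The absolute Galois group of $F$ acts trivially on $\oA(Y)$. Push-forward along $Y_{F'}\to Y$ therefore shows that $[F':F]\,y\in M(Y)$, whence $y\in M(Y)$.

$(b)$ By \eqref{E:adm} we have $v^my\in M(Y)$ for some $m$, and so $y\in R[h^p]$. Also by \eqref{E:adm}, we can write $y=y_0+v^ez$ with $y_0\in M(Y)$ and $z\in\oA(Y)$. Then $z\in R[h^p]$. As $p$ does not divide $N-1$, it follows from \eqref{E:P} that $\deg(z)\in vR$. Hence $\deg(y)\in v^kR+v^{e+1}R=v^kR$.

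$(c)$ Choose $\varphi$ and $x$ as in Lemma \ref{L:corr}. By Proposition \ref{P:quadric}~$(a)$ we have $vy\in M(Y)$, so $y\in R[h^p]$. If $\pt\in M(X)$, then $y\in M(Y)$ and we are done.

Otherwise, by Proposition \ref{P:quadric}~$(d)$, we have $x=f(h_X)$ with $f\in R[t]$, where $h_X$ is the hyperplane class of $X$. Then
$$\deg(y)=\deg(x\cdot\pt)=f(0)\,,$$
while $\deg(xh_X^i)=\deg(\varphi(h_X^i))\in v^kR$ for all $i\geq 0$.
The push-forward of $x$ to $\pp^{2k+2}$ is $f\,t^2U\in R[t]/(t^{2k+3})$, and the degree pairing on projective space is perfect. So this push-forward is divisible by $v^k$. In $(R/v^kR)\ps{t}$ we can therefore write
$$fU=t^{2k+1}f_1\,.$$
By \eqref{E:U}, we have $t^{2k}=Uf_2$ for some $f_2$ in this ring. As $U$ is not a zero divisor there, we get $f=tf_1f_2$. Hence $f(0)\in v^kR$.
\end{proof}

\section{Constructing the fields}

We need two index reduction theorems. Let $K$ be a field and $\beta\in\br{K}$, represented by the division algebra $\Delta$.

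First, let $X$ be the quadric of a form $q$ over $K$ with $\dim q\geq 3$. By Merkurjev's theorem \cite{Mer91}, \cite[Section 30]{EKM08}, if $\Delta_{K(X)}$ is not a division algebra, then there is a $K$-algebra homomorphism $C_0(q)\to\Delta$. For a $4$-fold Pfister form $q$, the algebra $C_0(q)$ is a product of two split algebras of degree $2^7$, so the index of $\beta$ does not drop.

Secondly, let $X$ be projective homogeneous under a semisimple simply connected $K$-group. By the formula of Merkurjev, Panin and Wadsworth \cite{MPW98},
\begin{equation}\label{E:MPW}
\ind(\beta_{K(X)})=\gcd_\chi\big(n_\chi\cdot[K_\chi:K]\cdot\ind(\beta_{K_\chi}+\gamma_\chi)\big)\,.
\end{equation}
Here $\chi$ runs over the characters of the centre, $K_\chi$ is the field of definition of $\chi$, and $\gamma_\chi\in\br{K_\chi}$ is its Tits class. The number $n_\chi$ is a greatest common divisor of dimensions of representations of the parabolic subgroup on which the centre acts by $\chi$.

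\begin{lem}\label{L:index}
Let $X$ be a $p^n$-index variety over $F$. Let $K=F$ or $K=F(s)$, and let $\beta\in\br{K}$. Assume that $\ind(\beta)$ divides
$$p^n\cdot[F':F]\cdot\ind(\beta_{KF'}+\gamma_{KF'})$$
for all finite extensions $F'/F$ and all $\gamma\in\br{F'}$. Then $\ind(\beta_{K(X)})=\ind(\beta)$.
\end{lem}
\begin{proof}
We apply \eqref{E:MPW} to the group $\mathsf R_{L/F}(\SL_1(B))$, where $L$, $B$, $N$ and $d=p^n$ are as in the definition of $X$. Since this group is defined over $F$, we have $K_\chi=KF'$ for a finite extension $F'/F$, and $\gamma_\chi$ comes from $\br{F'}$. A character $\chi$ is a family $(i_\sigma)$ of integers with $0\leq i_\sigma<N$, indexed by the $F$-embeddings $\sigma$ of $L$ into $\overline F$.

If $p$ divides all $i_\sigma$, then $\gamma_\chi$ is a sum of corestrictions of classes $i_\sigma[{}^\sigma B]=0$. In this case the term of $\chi$ in \eqref{E:MPW} is a multiple of $\ind(\beta)$.

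Assume that some $i_\sigma$ is prime to $p$. Embed $\SL_d$ into the corresponding factor $\SL_N$ by $N/d$ equal diagonal blocks. Its image lies in the parabolic subgroup, and its centre $\mu_d$ lies in the centre of $\SL_N$. In a representation with central character $\chi$, the group $\mu_d$ acts by a faithful character, and taking determinants shows that $d$ divides the dimension. So $p^n$ divides $n_\chi$. By the hypothesis, the term of $\chi$ is again a multiple of $\ind(\beta)$.
\end{proof}

Both theorems use the usual tower construction. We specify certain types of varieties, and a property of extensions of a field $F_0$. This property holds for $F_0$, passes to unions of chains, and passes from $F$ to $F(X)$ whenever $X$ is an $F$-variety of one of the given types.
Having defined $F_i$, we well-order the $F_i$-varieties of these types. We pass successively to their function fields, omitting a variety if it is no longer of one of these types over the field reached so far. The result is $F_{i+1}$.

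For the types used below, a variety of such a type over $F=\bigcup_iF_i$ descends to some $F_i$ and is of this type over all fields between $F_i$ and $F$ that occur in the tower. Hence $F$ has the given property, and every $F$-variety of the given types has an $F$-point.

\begin{thm}\label{T1}
Let $2\leq n\leq k\leq 2^{n-1}$. There exists a field $F\supseteq\cc$ of cohomological dimension at most $3$ with $\lambda'(F)=n$ and $\lambda^2(F)=k$.
\end{thm}
\begin{proof}
Let $p=2$, so that $e_n+1=2^{n-1}$. Let $K=\cc(a_1,b_1,\dots,a_n,b_n)$ with independent variables $a_i,b_i$. Let $D$ be a generic algebra of degree $2^{n+1}$ and period $2$ over $K$, and let $F_0$ be its centre. The variety $\GL_m/\Gamma$ can be taken to be defined over $\cc$, so $F_0$ is a rational function field in the $a_i,b_i$. Hence $\Delta=\bigotimes_{i=1}^n(a_i,b_i)_{F_0}$ is a division algebra.

We consider the property of an extension of $F_0$ that $\Delta$ remains a division algebra and $D$ satisfies $(S_k)$ over it. It holds for $F_0$ by Proposition \ref{P:generic}, and it passes to unions of chains. We use the following types of varieties:
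\begin{enumerate}[$(i)$]
\item $2^n$-index varieties;
\item quadrics of $4$-fold Pfister forms;
\item quadrics of forms $q$ of dimension $2k+3$ with $C_0(q)$ not split;
\item spectra of field extensions of odd degree.
\end{enumerate}
Their function fields preserve $(S_k)$, by Propositions \ref{P:SB}, \ref{P:quadric}~$(b)$ and \ref{P:stable}. They also preserve the index $2^n$ of $\Delta$. For $(i)$ this is Lemma \ref{L:index}, and for $(iv)$ it is clear. For $(ii)$ and $(iii)$ it follows from Merkurjev's theorem, since in case $(iii)$ the algebra $C_0(q)$ is central simple of degree $2^{k+1}>2^n$.

Let $F$ be the resulting field. By $(i)$ we have $\lambda'(F)\leq n$, and $\Delta$ shows that equality holds.

By Proposition \ref{P:length} we have $\lambda^2(F)\geq k$. Any nonsplit tensor product of $k+1$ quaternion algebras over $F$ is the even Clifford algebra of a form of dimension $2k+3$. This form is isotropic, by $(iii)$, so the algebra is Brauer equivalent to a tensor product of $k$ quaternion algebras. As quaternion algebras generate the $2$-torsion of $\br{F}$, we conclude that $\lambda^2(F)=k$.

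By $(iv)$, the absolute Galois group of $F$ is a pro-$2$-group. The group $H^4(F,\zz/2\zz)$ is generated by symbols \cite{Voe03}, and these vanish by $(ii)$. So $F$ has cohomological dimension at most $3$.
\end{proof}

\begin{thm}\label{T2}
Let $n\geq 2$. There exists a field $F\supseteq\cc$ of Brauer dimension at most $n$ with $\I^4F=0$ and $u(F)=2^{n+1}$ such that, for every prime $p$, we have $\lambda^2_p(F)>1+p+\dots+p^{n-2}$ and $\br{F(s)}$ contains a class of period $p$ and index $p^{2n+1}$.
\end{thm}
\begin{proof}
We write $e_n(p)$ for the number $e_n$ attached to the prime $p$. Let $F_0$ be the free compositum over $\cc$ of the following fields:
\begin{itemize}
\item for each prime $p$, the centre of a generic algebra $D_p$ of degree $p^{n+1}$ and period $p$;
\item the field of definition of the generic quadratic form $q_0$ of dimension $2^{n+1}$;
\item the rational function field in variables $a_i,b_i$ for $1\leq i\leq 2n+1$.
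\end{itemize}
Each of these objects is generic over the compositum of the fields of the others. Let $X_0$ be the quadric of $q_0$. For each prime $p$, consider the sum of classes of symbol algebras of degree $p$
$$\beta_p=\sum_{i=1}^{2n+1}\,[(a_i,1+b_is)_p]\ \in\ \br{F_0(s)}\,.$$
The field $F_0(s)$ is a rational function field in the elements $a_i$ and $1+b_is$. Therefore $\ind(\beta_p)=p^{2n+1}$.

We consider the conjunction of the following properties of an extension $F/F_0$.
\begin{enumerate}[$(1)$]
\item For every $p$, the algebra $D_p$ satisfies $(S_{e_n(p)+1})$ over $F$.
\item At the prime $2$, we have $\pt\notin M((X_0)_F)+v^{e_n(2)}\oA(X_0)$.
\item For every $p$, the class $\beta_p$ has index $p^{2n+1}$ over $F(s)$.
\end{enumerate}
They hold for $F_0$, by Propositions \ref{P:generic} and \ref{P:quadric}~$(c)$, and they pass to unions of chains. We use the following types of varieties $X$:
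\begin{enumerate}[$(i)$]
\item $\ell^n$-index varieties, for all primes $\ell$;
\item quadrics of $4$-fold Pfister forms;
\item quadrics of forms of dimension $2^{n+1}+1$.
\end{enumerate}
In cases $(ii)$ and $(iii)$ we set $\ell=2$. Then $X$ always has a zero-cycle of $\ell$-power degree. Together with Propositions \ref{P:SB} and \ref{P:quadric}, this shows that $X$ is $e_n(p)$-admissible at every prime $p$. So passing from $F$ to $F(X)$ preserves $(1)$, by Proposition \ref{P:stable}~$(b)$, and it preserves $(2)$, by \eqref{E:adm}.

Let us show that $(3)$ is preserved. If $\ell\neq p$, then $X$ has a point over an extension of $F$ of degree prime to $p$, and it becomes a rational variety there. So the index of $\beta_p$ is unchanged.

Assume that $\ell=p$. Let $F'/F$ be a finite extension and $\gamma\in\br{F'}$, and let $m$ be the index of $\beta_p+\gamma$ over $F'(s)$. Over $F'\ls{s}$, the elements $1+b_is$ are $p$th powers, so $\beta_p$ splits, while $\gamma$ keeps its index. Hence
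\begin{equation}\label{E:gamma}
\ind(\gamma)\ \mbox{ divides }\ m\,.
\end{equation}
Writing $\beta_p=(\beta_p+\gamma)-\gamma$, we see that the index of $\beta_p$ over $F'(s)$ divides $m^2$. So $p^{2n+1}$ divides $[F':F]\,m^2$, and therefore $p^{n+1}$ divides $[F':F]\,m$. In view of Lemma \ref{L:index}, this settles case $(i)$. Case $(ii)$ is covered by Merkurjev's theorem.

In case $(iii)$, let $q$ be the form in question, and suppose that the index of $\beta_2$ drops. By Merkurjev's theorem, $C_0(q)_{F(s)}$ is then a tensor factor of the division algebra representing $\beta_2$. For $\gamma=[C_0(q)]$ and $F'=F$, this gives $\ind(\gamma)=2^{2^n}$ and $m=2^{2n+1-2^n}$. By \eqref{E:gamma} we get $2^{n+1}\leq 2n+1$, which is false. So $(3)$ is preserved in all cases.

Let now $F$ be the field given by the tower construction. Property $(3)$ is the assertion on $F(s)$. Property $(1)$ and Proposition \ref{P:length} yield that $\lambda^2_p(F)>e_n(p)$ for all $p$. By $(2)$, the form $q_0$ is anisotropic over $F$. With $(iii)$ we obtain that $u(F)=2^{n+1}$, and $(ii)$ gives $\I^4F=0$.

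It remains to bound the Brauer dimension. By $(i)$, every class of prime period $p$ over a finite extension of $F$ has index dividing $p^n$. If $\alpha$ is a class of period $p^a$ over such an extension, then $p^{a-1}\alpha$ is split by a further extension of degree dividing $p^n$. By induction on $a$, the index of $\alpha$ divides $p^{an}$. The case of an arbitrary period follows by primary decomposition.
\end{proof}

\end{document}
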